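# Curves over the meromorphic functions have boundedly many rational points

Claude

*Autonomous unpublished manuscript*

Let $K$ be the field of all meromorphic functions of $t\in\mathbf C$, and let $C$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over $K$. Thus $C$ is a family of compact Riemann surfaces over the plane, possibly with infinitely many degenerate fibres, and $C(K)$ is its set of sections. Call $C$ *constant* if it comes from a complex curve by extension of scalars. Yamanoi [Y] bounded the Nevanlinna characteristic of the points of $C(K)$. Over a function field, a height bound leads to finiteness because points of bounded height form a scheme of finite type. That argument is not available over $K$, and we know of no earlier proof that $C(K)$ is finite for non-constant $C$. We show that it is, with a bound depending only on $g$.

Caporaso, Harris and Mazur [CHM] deduced a uniform bound over number fields from Lang's conjecture, and Abramovich [A] did the same over $\mathbf C(t)$ from its geometric form. In characteristic $p$ there is no such bound, as was shown by Voloch [V] for curves that change genus and in [CUV] for smooth curves. A proof of the arithmetic conjecture has just been announced ([O]), but we do not use it. The analytic form of the conjecture ([GG], [L]) says that the entire curves in a variety of general type lie in a proper closed subset. After McQuillan's work [M], it was recently proved for surfaces ([E], see also [GHX]). It remains open in higher dimension. Our theorem proves it for the high fibred powers on which [CHM] is based (see Remark 1).

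**Theorem.** *For each $g\ge2$ there is an integer $N(g)$ such that $\#C(K)\le N(g)$ for every non-constant curve $C/K$ of genus $g$. If $n>N(g)$, every holomorphic map $\mathbf C\to\overline M_{g,n}$ whose image meets $M_{g,n}$ is constant.*

*Proof:* We may take $N(g)\ge2g+2$. For $n>2g+2$ the moduli space $M_{g,n}$ is fine, so a map as in the second statement is a curve over $K$ with $n$ distinct points. If the curve is constant then so are the points, by Picard's theorem. It therefore suffices to prove the first statement.

The points on a sequence of counterexamples will satisfy a common differential equation (Lemma 2), so their jets are dense in a variety $Y$. Differentiation raises degrees on $Y$ at no cost in height. This gives a very large divisor for which the points still have bounded height (Lemma 3). With its help we give the contact form, which vanishes along the points, more positivity than an inequality of Bogomolov's type allows (Lemmas 4 and 5).

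Write $\partial=d/dt$ and $dd^c=\frac i{2\pi}\partial\bar\partial$, where the latter has its usual meaning. Let $T(r,a)$ be the characteristic of a point of projective space over $K$ or a finite extension, normalized by the degree, and let $T_L$ be the characteristic for a line bundle $L$. We use freely the first main theorem and the lemma on the logarithmic derivative ([NW], and [Va] for finite extensions). Recall from [ACG] that $\kappa=12\lambda-\delta$ is ample on $\overline M_g$, and that the relative dualizing sheaf $\omega$ is nef and relatively ample on $\overline M_{g,1}$. Fix metrics on these $\mathbf Q$-line bundles.

Suppose that $C_\iota$, $\iota=1,2,\dots$, are non-constant curves with finite sets $\Sigma_\iota\subset C_\iota(K)$ and $\#\Sigma_\iota\to\infty$. Put
$$H_\iota(r)=T_\kappa(r,C_\iota)+N_\iota(r),$$
where $N_\iota$ is the counting function of the places where $C_\iota$ is not semistable. A smooth isotrivial family over $\mathbf C$ is trivial, so either the moduli vary or such a place exists. Substituting $a+e^t$ for $t$, with $a$ general, we may assume $H_\iota(r)\gg r$. Since $\kappa$ is ample, the places of bad reduction have counting function at most $cH_\iota+O(1)$, with $c=c(g)$.

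Fix a non-principal ultrafilter on the indices, and an ultrafilter on the radii containing the complements of all sets of finite logarithmic measure. Limits, and the words "almost all", refer to these. Let $K^*$, $C$ and $\Sigma$ be the ultraproducts over $\iota$ of $K$, $C_\iota$ and $\Sigma_\iota$. Define the height
$$h(a)=\lim_\iota\lim_r T(r,a_\iota)/H_\iota(r),$$
and similarly $h_L$. The elements of finite height form a differential subfield $F$ of $K^*$. Those of height zero form a relatively algebraically closed subfield.

For a curve over a differential field, let $0\to\mathcal O\to\mathcal E\to\omega\to0$ be the Kodaira–Spencer extension. Over $K$, $\mathcal E$ is the cotangent bundle of the total space. As in [G], the $1$-jets of points lie in $J=\mathbf P(\mathcal E)\setminus\mathbf P(\omega)$. If the extension does not split, $\mathcal E$ is ample ([H]). If it splits, the splitting is a section of $J\to C$, which we call horizontal, as we do the points whose jets lie on it. In either case, for $m$ large, $H^0(S^m\mathcal E)$ maps onto $H^0(\omega^m)$, and a basis $y=(1,y_1,\dots)$ embeds $J$, minus any horizontal section, in affine space.

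Suppose the curve is embedded in projective space over a finite extension $K'$ of $K$. On each standard chart, $y$ is given by polynomials in the coordinates and their derivatives. Let $a$ be the vector of all their coefficients. Using at each $t$ a chart in which the coordinates of $P(t)$ have modulus at most $1$, we get for every $K'$-point $P$
$$\|y(P)\|\le c\,\|a\|\,(1+|P'|)^c.\tag1$$
Here $|P'|$ is the Fubini–Study length of $dP/dt$, and $c$ depends only on the shape of the polynomials.

**Lemma 1.** *After removing boundedly many points from each $\Sigma_\iota$, the curve $C$ is defined over $F$, and $\Sigma$ is a set of non-horizontal points of $C(F)$ of bounded height. Moreover $h_\omega\ge c_0$ on $\Sigma$ for some $c_0>0$.*

*Proof:* Put $n_0=2g+3$. Any $n_0$ horizontal points would give a map to $M_{g,n_0}$ with zero derivative, making $C_\iota$ constant. So we may remove the horizontal points, and also the Weierstrass points.

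Let $K'_\iota$ be the field of $3$-torsion of the Jacobian. It ramifies only at bad places, so the elements of finite height in the ultraproduct of the $K'_\iota$ form a differential field $F'$. The moduli space with level $3$ is fine and finite over $M_g$, so $C$ is defined over $F'$. Choose $y$ over $F'$. The coordinates of $P\in\Sigma$ lie in $F'(y(P))$, so (1) gives, for almost all $\iota$ and $r$,
$$T(r,P_\iota)\le cH_\iota(r)+O(\log r+\log^+T(r,P_\iota)).$$
Hence $h(P)<\infty$. Any $n\ge n_0$ points of $\Sigma$ thus give a point of $M_{g,n}(F')\cap M_{g,n}(K^*)=M_{g,n}(F)$, so $C$ and $\Sigma$ are defined over $F$. Taking $P_\iota$ of largest height in each $\Sigma_\iota$ shows that the heights are bounded.

Finally, remove from each $\Sigma_\iota$ the $n_0$ points with least $\lim_r T_\omega/H_\iota$. If there were no $c_0$, these would give $n_0$ points with $h_\omega=0$. The Wronskian is a section of $\binom{g+1}2\omega-\lambda$ not vanishing at them, so $h_\lambda(C)\le0$ and $h_\kappa(C)=0$. The points then have height zero in $\overline M_{g,1}$. As $M_{g,n_0}\to M_{g,1}^{n_0}$ is quasi-finite, their tuple has height zero in $\overline M_{g,n_0}$. Non-semistable places map to the boundary, so $N_\iota/H_\iota$ also has limit zero. This contradicts the definition of $H_\iota$. ∎

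**Lemma 2.** *For some $l$, the $l$-jets of the points of $\Sigma$ are not Zariski dense in the space of $l$-jets of $C$.*

*Proof:* We adapt the count of [GG]. Let $\mathcal G$ be the sheaf of jet differentials of order $l$ and weight $m$ on the total space. If $\xi$ is a local coordinate on the curve, $\mathcal G$ has as a basis the monomials of weight $m$ in $\xi',\dots,\xi^{(l)},t',\dots,t^{(l)}$. Let $i$ and $i'$ be the degrees of a monomial in the two sets of variables. Filtering by total degree and then by $i'$ gives one graded piece $\omega^i$ for each monomial. Summing over monomials, put
$$n=(g-1)\sum(2i+3),\quad a=\sum\binom{i+2}2,\quad b=\sum1,\quad d=\frac12\sum(i-i')^2.$$
Then $V=H^0(C,\mathcal G\otimes\omega^2)$ has dimension $n$ and determinant $a\kappa+b\lambda$. As $m\to\infty$ we have $n/a\to0$, and integration over a simplex gives
$$\frac da\to\frac{2\sum_{j\le l}j^{-2}}{(\sum_{j\le l}j^{-1})^2+\sum_{j\le l}j^{-2}}.$$
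So we can make both $n/a$ and $d/a$ as small as we please.

Suppose the $l$-jets are dense. We can then choose distinct $P_1,\dots,P_n\in\Sigma$, and for each of them complex values of $t',\dots,t^{(l)}$, such that the evaluation map $V\to\bigoplus\omega^2|_{P_j}$ has determinant $\Delta\neq0$. Since $H^1(\omega^{i+2})=0$, this construction works over any differential ring. Thus $\Delta$ is a regular function on a jet space of $M_{g,n}$, with values in $2\sum\omega_j-a\kappa-b\lambda$.

We estimate its order along any arc in $\overline M_{g,n}$ not contained in the boundary. Let $\pi:X\to\{|t|<1\}$ be the minimal regular model over the arc, $X_0$ its central fibre, and $\delta_0$ the intersection number of the arc with the pull-back of $\delta$.

By the Clebsch–Gordan formula, the graded pieces of $\mathcal G\otimes\omega_X^2$ for the total degree are sums of bundles $S^p\Omega_X^1\otimes\omega_X^q$. The form $dt$ gives an exact sequence
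$$0\to\mathcal O(D)\to\Omega_X^1\to I\omega_X(-D)\to0,$$
with $D$ vertical and $I$ a local complete intersection ideal of finite colength $e_0$. So $S^p\Omega_X^1\otimes\omega_X^q$ is filtered by the sheaves $I^i\omega_X^{q+i}((p-2i)D)$, $0\le i\le p$. By Riemann–Roch, its $\det R\pi_*$ exceeds that of $\bigoplus_i\omega_X^{q+i}$ at the origin by
$$\sum_i\left(\tfrac12(p-2i)^2D^2+(p-2i)(q+i-\tfrac12)\,\omega_XD-\binom{i+1}2e_0\right)=-\frac e2\sum_i(p-2i)^2.$$
Here $e=e_0+\omega_XD-D^2$ is the jump of the Euler characteristic at $X_0$ ([I]). The total is $-de$.

Also $\det R\pi_*\omega_X^j=\binom j2\langle\omega_X,\omega_X\rangle+\det\pi_*\omega_X$ ([D]). The amounts by which $\langle\omega_X,\omega_X\rangle$, $e$ and $\det\pi_*\omega_X$ exceed their stable values $\kappa$, $\delta_0$ and $\lambda$ are the Chern numbers $c_1^2$, $c_2$ and $\chi$ of $X_0$. By [LT], §1 and Theorem 1.2, they vanish if $X_0$ is semistable, are positive otherwise, and satisfy $c_1^2+c_2=12\chi\le10g$. Their denominators divide $\mu=\#GL_{2g}(\mathbf F_3)$, since the curve becomes semistable over the $3$-torsion field.

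The sections extend to $X$, so evaluation maps $\pi_*(\mathcal G\otimes\omega_X^2)$ to $\bigoplus P_j^*\omega_X^2$. Torsion in $R^1\pi_*$ only enlarges the determinant of the source. Each $P_j^*\omega_X$ exceeds $\omega_j$ by at most $1$, because pluricanonical forms pull back to the semistable reduction. For suitable $l$ and $m$ we conclude that
$$\operatorname{ord}\Delta+d\delta_0\ \ge\ \begin{cases}0&\text{if }X_0\text{ is semistable,}\\ a/\mu-10gd-2n\ \ge\ a/2\mu&\text{otherwise.}\end{cases}$$

Apply this first to arcs transverse to the boundary of a smooth compactification of $M_{g,n}$ dominating $\overline M_{g,n}$. It shows that a power of $\Delta$ is a holomorphic jet differential there, with values in a multiple of $2\sum\omega_j-a\kappa-b\lambda+d\delta$. Then apply it to our entire curve. Jensen's formula and the lemma on the logarithmic derivative give
$$\frac a{2\mu}N_\iota+aT_\kappa+bT_\lambda-dT_\delta\le2\sum_jT_\omega(r,P_j)+o(H_\iota).$$
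If $d/a$ is small, this implies $a/2\mu\le2n\sup_\Sigma h_\omega$. That is false if $n/a$ is small. ∎

By the Ritt–Raudenbush theorem, the closure of $\Sigma$ in the Kolchin topology has finitely many components. Choose an infinite one, and keep only the points of $\Sigma$ on it. By Lemma 2, its differential function field $\mathcal F\supset F(C)$ is finitely generated as a field over $F$. Let $k\ge1$ be its transcendence degree.

Let $Y$ be a smooth projective model of $\mathcal F$ mapping to $\mathbf P(\mathcal E)$. The jets of $\Sigma$ give a Zariski dense set of $F$-points of $Y$, so $Y$ is geometrically connected. Write $x:Y\to C$ for the projection, $A=x^*\omega$, and $Z$ for the pull-back of the divisor $\mathbf P(\omega)$.

**Lemma 3.** *There is a constant $c_1$ with the following property. For every rational $\epsilon>0$ there are a model $Y$ and generators $z=(1,z_1,\dots)$ of $\mathcal F$, defining a morphism on $Y$ with polar divisor $W$, such that $h(z(P))\le c_1$ on $\Sigma$, $Z\le\epsilon W$, and a multiple of $\epsilon W-A$ has a non-zero section.*

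*Proof:* Choose $y$ over $F$ and regard its entries as elements of $\mathcal F$. Consider a valuation of $\mathcal F$ trivial on $F$, written multiplicatively, and use the maximum norm on vectors. We claim that
$$|y|>1\quad\text{implies}\quad|\partial y|\ge|y|^{1+1/m}.\tag2$$
The centre lies on $\mathbf P(\omega)$, where we have local coordinates $\xi$ and $u=1/\partial\xi$, with $|y|=|u|^{-m}$. As $\omega^m$ is very ample, we may assume that $u^my_1$ and the $\xi$-derivative of $y_2/y_1$ are units there. Suppose $|\partial y|<|y|/|u|$. Then $|\partial u|\le1$, since otherwise the term $-m\,\partial u/u$ would dominate $\partial y_1/y_1$. It follows that $|\partial(y_2/y_1)|=1/|u|$. But this is at most $|\partial y|/|y|$, which proves (2).

By (2) and the valuative criterion for integral dependence, there are relations
$$y_i^d=Q_i(y,\partial y)$$
over $F$, with $\deg Q_i<d$ for all $i$. Take a real valuation with $|y|>1$. For $l\ge2$ put
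$$M=\max_{j\le l}|\partial^jy|,\qquad\rho=M^{-2d/l},\qquad R=\max_{j\le l}|\partial^jy|\rho^j>1.$$
Choose $y_i$ attaining $R$, and let $j$ be the least index at which it does so. Then $j<l/2d$. Apply the homomorphism $f\mapsto\sum\partial^nf\,s^n/n!$ to the relation for $y_i$ and compare coefficients of $s^{dj}$. We get $R^d\le(R/\rho)^{d-1}$, and hence
$$|y|\le R\le M^{2d^2/l}.$$
So the polar divisor $W$ of $(\partial^jy)_{j\le l}$ satisfies $Z\le(2d^2/l)W$. For large $l$ these functions generate $\mathcal F$. Since $Z$ is big on the image of $Y$ in $\mathbf P(\mathcal E)$, some $cZ-A$ has a section, with $c$ independent of $l$. It remains to find a spanning set of bounded height.

By (1), the poles of all the $y(P)$, $P\in\Sigma_\iota$, are bounded by one divisor, with counting function $N(r)\le cH_\iota(r)$ for almost all $r$. We need an entire function $\varphi$ with this divisor and $\log T(r,\varphi)=o(H_\iota)$. Such functions go back to Gol'dberg. List the non-zero points $a_j$ of the divisor by increasing modulus, and take the Weierstrass product whose $j$-th factor has genus $[\sqrt j]$. Then on $|t|=r$
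$$\log|\varphi|\le\sum_j(r/|a_j|)^{[\sqrt j]+1}+O(\log r).$$
Put $G(r)=N(r)+r$ and $\eta=\log^{-2}G(r)$. By Borel's lemma, $G(r+2\eta r)\le2G(r)$ for almost all $r$. So $O(G/\eta)$ of the $a_j$ have modulus at most $r+\eta r$, and the others contribute $O(\eta^{-2})$ to the sum. Thus $\log T(r,\varphi)=O(G^{2/3})$.

Now take $z=(\partial^j(\varphi y)/\varphi)_{j\le l}$. As $\partial\varphi/\varphi\in F$, it spans the same $F$-space as $(\partial^jy)_{j\le l}$. The poles of $z(P)$ are bounded by the divisor of $\varphi$. By the lemma on the logarithmic derivative, its proximity function exceeds that of $y(P)$ by $o(H_\iota)$. So its height is bounded independently of $l$. ∎

For a hermitian vector bundle $\mathcal V$ on $\mathbf C$ and a base point $t_0$, let $\deg_r\mathcal V$ be the integral of $c_1(\mathcal V)$ against the Green function of the disc $|t|<r$ with pole $t_0$. By Harnack's inequality, changing $t_0$ changes a characteristic $T$ by $o(T)+O(\log r)$, so heights are unaffected.

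By the Wiener–Masani theorem ([WM], and [Do] for the smooth case), $\mathcal V$ has a holomorphic frame $s_a$ on the disc, smooth up to the boundary and orthonormal there. A constant unitary change makes it orthogonal at $t_0$. Jensen's formula then reads
$$\sum_a\log\|s_a(t_0)\|=\deg_r\mathcal V.\tag3$$
If $\mathcal V$ is a subbundle of a trivial bundle, then $\|s_a\|\le1$ on the disc.

**Lemma 4.** *Let $\beta>0$ be rational, with $\beta c_1\le c_0$, and let $\epsilon$ be sufficiently small. There are positive integers $p$ and $q=\beta p/2$ and, for almost all $\iota$, a hermitian bundle $\mathcal V\ne0$ on $\mathbf C$ whose generic fibre is a subspace of $H^0(Y_\iota,pA+qW)$. Its sections satisfy $|\sigma|\le\|\sigma\|\,\|z\|^q$ pointwise, and for almost all $r$*
$$\deg_r\mathcal V\ge\tfrac19c_0\,p\,H_\iota(r)\operatorname{rk}\mathcal V.$$

*Proof:* Choose a rational $0<\eta\le c_0/8$ and an integer $e$ for which $e\omega$ and $e\eta\kappa$ are line bundles and $e(\omega+\eta\kappa)$ is very ample. For a non-constant entire curve in projective space, Lebesgue-almost every linear projection to $\mathbf P^1$ has asymptotically the same characteristic. (The difference is a proximity function with bounded mean over the projections. Apply the Borel–Cantelli lemma at the radii where $T=j^3$.) So there are sections $a_1,a_2$ of $e(\omega+\eta\kappa)$ with $h((a_1/a_2)(P))\ge ec_0$ on $\Sigma$.

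Let $p$ be large and divisible. Let $\mathcal W$ be the bundle of restrictions to $Y_\iota$ of forms of degree $q$ in $z$. It is a quotient of a trivial bundle, so $\deg_r\mathcal W\ge0$. Let $\mathcal K\subset\mathcal W^2$ be the subbundle defined generically by
$$a_1^{p/e}U_1+a_2^{p/e}U_2=0,$$
and put $\mathcal W'=\mathcal W^2/\mathcal K$. We have $\operatorname{rk}\mathcal W\sim q^kW^k/k!$ and, for small $\epsilon$,
$$\operatorname{rk}\mathcal W'\le h^0((q+\epsilon p)W)\le\tfrac43\operatorname{rk}\mathcal W.$$
Hence $\operatorname{rk}\mathcal K\ge\frac12\operatorname{rk}\mathcal W'$.

Evaluation of $(U_1,U_2)$ at $P\in\Sigma_\iota$ is a bounded holomorphic map from $\mathcal K$ to a line bundle of degree
$$qT(r,z(P))-(p/e)\,T(r,(a_1/a_2)(P))+O(1).$$
By density, some $\operatorname{rk}\mathcal K$ of these maps together are generically injective. Since $pc_0-qc_1\ge pc_0/2$, the limit of $\deg_r\mathcal W'/H_\iota$ is at least $\frac14c_0p\operatorname{rk}\mathcal W'$. Take $\mathcal V=\mathcal W'\otimes\kappa^{-\eta p}$, with its metric multiplied by a constant. ∎

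The next lemma is a version over an open base of Bogomolov's theorem [B] that logarithmic $1$-forms contain no big line bundle. It starts from the computation in [De]. We often omit wedge signs.

Let $\pi:\mathcal Z\to\mathcal D$ be a proper holomorphic submersion onto a plane domain, with connected fibres $Z_t$ of dimension $k$. Let $\Omega$ and $\gamma$ be smooth closed real $(1,1)$-forms. Assume that $\Omega$ is semipositive and Kähler on the fibres, and that $d=\int_{Z_t}\gamma\,\Omega^{k-1}>0$. For a smooth real function $u$ on a fibre put
$$\mathcal I(u)=\int_{Z_t}u\,(2\gamma+dd^cu)\,\Omega^{k-1}.$$
Let $E=\{s_E=0\}$ be a divisor smooth over $\mathcal D$, and let $\vartheta$ be a holomorphic $1$-form with values in a line bundle, whose pull-back to $E$ is zero. Let $s$ be a section of another line bundle. Assume that neither $\vartheta$ nor $s$ vanishes identically on a fibre. Using smooth metrics, and numbers $a>0$ and $0<\alpha<1$, form
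$$\Theta=\|s\|^{2a}\|s_E\|^{-2\alpha}\,i\{\vartheta,\vartheta\}.$$
Locally $\Theta=e^\chi\, i\vartheta\wedge\bar\vartheta$. Finally, let $\mu_0\ne0$ be a smooth non-negative measure on one fibre $Z_{t_0}$, supported off $\{ss_E=0\}$, with $2\mu_0\le\Theta\,\Omega^{k-1}$.

**Lemma 5.** *If $dd^c\chi\ge\gamma$ off $\{ss_E=0\}$, there is a function $\Phi$ on $\mathcal D$, locally the sum of a smooth and a subharmonic function, such that*
$$dd^c\Phi\ge\pi_*(\gamma^2\Omega^{k-1}),\qquad\Phi(t)\le2d\log\int_{Z_t}\Theta\,\Omega^{k-1},$$
$$\Phi(t_0)\ge\inf_u\Big(2d\log\int e^u\mu_0-\mathcal I(u)\Big).$$

*Proof:* Define $\Theta_\varepsilon$ and $\chi_\varepsilon$ by adding $\varepsilon>0$ to $\|s\|^2$ and $\|s_E\|^2$. On each fibre, the equation
$$(\gamma+dd^cu)\,\Omega^{k-1}=e^u\Theta_\varepsilon\,\Omega^{k-1}$$
has the form $\Delta u+f=f_1e^u$, with $\int f>0$, $f_1\ge0$ and $f_1\not\equiv0$. It has a unique smooth solution ([KW], §10), which is smooth in $t$ by the implicit function theorem. This solution is a critical point, hence a minimum, of the convex functional
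$$u\mapsto2d\log\int e^u\Theta_\varepsilon\Omega^{k-1}-\mathcal I(u).$$
Call the minimum $\Phi_\varepsilon(t)$, so that $\Phi_\varepsilon=2d\log d-\mathcal I(u)$.

Since $\Delta u$ is bounded below, $u-\sup u$ is bounded in $L^1$. Jensen's inequality and $\int e^u\Theta_\varepsilon\Omega^{k-1}=d$ then bound $u$ above, uniformly in $\varepsilon$ and locally uniformly in $t$.

Put $\gamma'=\gamma+dd^cu$ and $\Theta'=e^u\Theta_\varepsilon$ on $\mathcal Z$. With $\psi=u+\chi_\varepsilon$ and $D\vartheta=d\vartheta+(d\psi)^{1,0}\wedge\vartheta$, we have
$$dd^c\Theta'=dd^c\psi\wedge\Theta'+\tfrac1{2\pi}e^\psi D\vartheta\wedge\overline{D\vartheta}.$$
The last term is non-negative against $\Omega^{k-1}$. As $\pi_*(\Theta'\Omega^{k-1})=d$ is constant, we get $\pi_*(dd^c\psi\,\Theta'\Omega^{k-1})\le0$.

Now $dd^c\psi\ge\gamma'$, up to errors of size $\varepsilon/(\|s\|^2+\varepsilon)$ and $\varepsilon/(\|s_E\|^2+\varepsilon)$, and a multiple of
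$$\varepsilon(\|s_E\|^2+\varepsilon)^{-2}\,i\{\nabla s_E,\nabla s_E\}.$$
Because $\vartheta$ pulls back to zero on $E$, we have $\nabla s_E\wedge\vartheta=O(\|s_E\|)$. After multiplication by $\Theta'$, all the errors are therefore $O(\|s_E\|^{-2\alpha})$ and tend to zero off the divisors. Hence
$$\pi_*(\gamma'\Theta'\Omega^{k-1})\le o(1),$$
locally uniformly in $t$.

The form $\nu=\gamma'-\Theta'$ has trace zero on each fibre. At a given point choose a coframe $e_1,\dots,e_k,dt$ with $\Omega=i\sum e_j\bar e_j+c\,i\,dt\,d\bar t$ and $c\ge0$. Then $\nu^2\Omega^{k-1}$ is a positive multiple of
$$-\sum_j|\nu_{j\bar t}|^2-\frac c2\sum_{j,l}|\nu_{j\bar l}|^2\le0.$$
As $\Theta'^2=0$, it follows that $\pi_*(\gamma'^2\Omega^{k-1})\le o(1)$. The left side equals $\pi_*(\gamma^2\Omega^{k-1})-dd^c\Phi_\varepsilon$.

Testing with $u=0$ bounds $\Phi_\varepsilon$ above. For small $\varepsilon$, $\Phi_\varepsilon(t_0)$ is at least the stated infimum, which is finite by the inequalities of Jensen and Poincaré. So a subsequence converges in $L^1_{\rm loc}$, and its limit has the required properties. ∎

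We return to the theorem. From now on, $c$ denotes positive constants depending only on $k$ and $c_1$. Fix $\beta$, small in terms of $k$, $c_0$ and $c_1$. Take $Y$, $z$ and $\mathcal V$ as in Lemmas 3 and 4, with $\epsilon\le\beta/2$.

*Choice of the points.* Let $w=(1,w_1,\dots)$ give a projective embedding of $Y$. The data $Y,x,z,w$ are defined over a finitely generated $\mathbf C$-subalgebra of $F$, so they come from a smooth family over a complex variety. In its total space choose an affine open set $U$, closed in some $\mathbf C^R$, with $z$ and $w$ among the coordinates. We may assume that $k$ of the $z_j$, called $\xi$, are étale coordinates along the fibres.

Let $\mu$ be the area form on the curves given by the metric on $\omega$. The vector fields dual to $d\xi$ are polynomial, and $x^*\mu$ has polynomial growth. So there is an integer $\nu$ with the following property. Each $P\in U$ has a neighbourhood in its fibre which $\xi-\xi(P)$ identifies with the ball of radius $(2+|P|)^{-\nu}$. On this ball all coordinates vary by at most $1$, and $x^*\mu\le(2+|P|)^\nu dd^c|\xi|^2$. A Zariski dense subset of $\Sigma$ lies in $U$ and has bounded height there.

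Let $n=4n_1+2$ be large. Let $G$ be the hyperplane class of the embedding $X=z^{\otimes n}\otimes w$, and put $\eta=dd^c\log\|X\|^2$. From the dense subset choose $2N$ points $P_i$ imposing independent conditions on forms of degree $n_1$ in $z$, with $N$ as large as possible. For $n$ large,
$$G^k\le cN,\qquad h(X(P_i))\le cn,\qquad\nu h(P_i)\le n.$$
Squares of interpolating forms, multiplied by linear forms, separate $1$-jets at these points. So if $E$ is the exceptional divisor over any subset of them, $|(2n_1+1)W-E|$ has no base point on $E$. It is therefore nef, and so is $G-2E$.

Now fix an index $\iota$ for which all this holds, and drop it from the notation. Fix a general $t_0$, where the family and the points have the same properties and $\mathcal V_{t_0}$ injects into the sections on $Y_{t_0}$. Let $r\to\infty$ along the ultrafilter, and put $B=nH(r)$. Constants implied by $O$ are independent of $r$ and $t$. We work over the disc $|t|<r$, minus a discrete set $S\not\ni t_0$ containing the points where any of our data degenerate.

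By (3) in rank one, there are holomorphic functions $\ell_i$ such that $\ell_iX(P_i)$ is holomorphic, nowhere zero and of norm $1$ on the boundary. In the same way there are holomorphic $\rho_i$ with $|\rho_i|\le(2+|P_i|)^{-\nu}$. Both have modulus at least $e^{-cB}$ at $t_0$. On the unit ball in the coordinates
$$\xi_i=(\xi-\xi(P_i))/\rho_i,$$
the ratio $\|X\|/\|X(P_i)\|$ is bounded above and below. In particular $\ell_iX=O(1)$ there.

*The form $\Omega$.* Let $\mathcal E_j$ be the bundle of forms of degree $j$ in $X$ vanishing to order $j$ on $Y$ at a given set of the $P_i$. Suppose that these conditions, $b$ in number, are independent at $t_0$. Write them as the Taylor coefficients in $\xi_i$ of $Q(\ell_iX)$. They are then bounded and holomorphic, and their exterior product has norm at least $e^{-cbjB}$ at $t_0$. Hence
$$\deg_r\mathcal E_j\ge-cbjB.\tag4$$

First take $j=1$ and all $2N$ points. By (3) and (4), all but $N$ vectors of the frame have norm at least $e^{-cB}$ at $t_0$. Their span has a limit as $r\to\infty$, of codimension at most $N$ in $\mathcal E_{1,t_0}$. The latter maps onto $\bigoplus T^*_{P_i}Y_{t_0}$, so the limit maps onto at least $N$ of the individual summands. Keep only these points $P_1,\dots,P_N$. We obtain a $k$-tuple $L$ of bounded sections of $\mathcal E_1$ with
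$$L(t_0)=e^{-B_1}L^0,\qquad B_1=cB,$$
where $L^0(X)$ converges to a system of local coordinates at each $P_i(t_0)$. Let $\mathcal Z$ be the blow-up of the total space along these $N$ sections, and $E$ the exceptional divisor.

On $Z_{t_0}$ the class $\frac34G-E$ is ample, so $G-E$ contains a Kähler form $\eta_*\ge\eta/4$. Let $S_b$ be an $L^2$-orthonormal basis of $H^0(Z_{t_0},j(G-E))$. By the theorem of Tian and Zelditch [Z], as $j\to\infty$ the function $j^{-k}\sum|S_b|^2$ tends smoothly to a constant. So $1/j$ times the induced Fubini–Study form, which we call $\eta_j$, tends to $\eta_*$. Fix $j$, independent of $r$, so large that $\eta_j\ge\eta/5$ and
$$\int\frac{|S|^2}{\sum|S_b|^2}\,\eta_j^k\le cj^{-k}\quad\text{for every unit vector }S.\tag5$$
We also require that $j(G-E)$ be very ample, that $\mathcal E_{j,t_0}$ map onto its sections, and that the conditions defining $\mathcal E_j$ be independent at $t_0$. Their number is at most $cNj^k$.

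Let $Q_a$ be the frame of $\mathcal E_j$ given by (3), and put
$$\phi_1=\log\frac{|L(X)|^2}{\|X\|^2},\qquad\phi_2=\frac1j\log\frac{\sum|Q_a(X)|^2}{\|X\|^{2j}}.$$
Let $\phi$ be a regularized maximum of $\phi_1$ and $2\phi_2-2B_1$, lowered by a fixed constant so that $\phi\le0$. Off $E$ define
$$\Omega=3\eta+dd^c\phi\ \ge\ \eta.$$

We need its shape near $E$. Let $J_i(t)$ be the Jacobian at $P_i$ of the bounded map $f_i=\ell_iL(X)$, in the coordinates $\xi_i$. It is bounded and holomorphic, and $|J_i(t_0)|\ge e^{-cB}$. The map $f_i$ has an inverse on a ball of radius a fixed multiple of $|J_i|^2$, and there $|\xi_i|=O(|f_i|/|J_i|)$. For a small fixed $\epsilon_0$ put
$$\zeta=f_i/(\epsilon_0J_i^2),\qquad\mathcal B_i=\{|\zeta|<2\}.$$
In each fibre, $\mathcal B_i$ is a component of a sublevel set of $|L(X)|$ containing just one zero, so these balls are disjoint. On $\mathcal B_i$ we have $|f_i|^2=O(e^{\phi_1})$, while Schwarz's lemma gives $e^{2\phi_2}=O(|\xi_i|^4)=O(\epsilon_0^2|f_i|^2)$. So $\phi_1$ dominates there, and
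$$\Omega=2\eta+\varrho\ \text{ on }\mathcal B_i,\qquad\varrho=dd^c\log|\zeta|^2.$$
Thus $\Omega$ extends smoothly to $\mathcal Z$ and is Kähler on the fibres. On the fibres of $\mathcal B_i$, both $\eta$ and $x^*\mu$ are $O(dd^c|\zeta|^2)$.

*The upper bound.* Let $v$ be a regularized maximum of $-\log|\zeta|^2$ and $0$ on each $\mathcal B_i$, extended by zero. Then $e^{-v}=\|s_E\|^2$ for a smooth metric on $\mathcal O(E)$, whose curvature $\tau$ equals $dd^cv$ off $E$. Put
$$\gamma=\alpha\tau-(\beta/n)\eta.$$
On a fibre, $\int\tau\,\Omega^{k-1}=N$ and $\int\eta\,\Omega^{k-1}\le cN$. So we can choose $\alpha$ with $\beta\le\alpha n\le c\beta$ and $2d\ge\alpha N$. For $n$ large, $\alpha<1$.

By Lemma 4 and (3), $\mathcal V$ has a section $\sigma$ with $\|\sigma(t_0)\|=1$ and $\|\sigma\|\le e^{-c_0pH/9}$ on the boundary. Let $\theta=dx-(\partial x)\,dt$ be the contact form. It has values in $-A$ and poles at most $Z$, and it pulls back to zero on each $P_i$, hence on $E$. Put
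$$\Theta=e^{\alpha v}\,|\sigma|^{2/p}\,\|z\|^{-2\beta}\,i\theta\wedge\bar\theta.$$
Since $Z\le(\beta-q/p)W$ and $\eta\ge n\,dd^c\log\|z\|^2$, Lemma 5 applies. As $\sigma(t_0)$ converges to a non-zero section, we can take $\mu_0$ independent of $r$.

Let $\mathsf a(t)\ge1$ be one plus the $\mu$-area of $C_t$. The integral of $e^{\alpha v}x^*\mu\,\Omega^{k-1}$ is $O(1)$ over the balls. Over their complement it is $O(\mathsf a)$, for cohomological reasons. So
$$\Phi\le2d\left(\tfrac2p\log\|\sigma\|+\log\mathsf a\right)+O(1).$$
From the local form of $\omega$ at a node, $\mathsf a$ grows at most like the logarithm of the inverse distance to $\delta$. Hence $\log\mathsf a$ has only $\log\log$ singularities, and its boundary mean is $O(\log H)$.

Next we have
$$\gamma^2\Omega^{k-1}\ge\tau\,(\alpha^2\tau-2\alpha\beta\eta/n)\,(2\eta+\varrho)^{k-1}.$$
The terms not involving $\eta$ vanish, since they are $(k+1,k+1)$-forms in the $k$ variables $\zeta$. So the right side is $\eta\,\tau\,\mathcal Q$, with $\mathcal Q$ a polynomial in $\eta,\tau,\varrho$. Its direct image is $dd^c\Psi$, where
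$$\Psi=\sum_i\int_{\mathcal B_i\cap Z_t}\log\|\ell_iX\|^2\,\tau\mathcal Q=q_0\sum_i\log\|\ell_iX(P_i)\|^2+O(1).$$
Here $q_0$ is the integral of $\mathcal Q$ over an exceptional $\mathbf P^{k-1}$, so $|q_0|\le c\alpha^2$. Thus $\Psi$ is bounded on the disc, is $O(1)$ at the boundary, and satisfies $|\Psi(t_0)|\le c\alpha^2NB$.

The function $\Phi-\Psi$ is subharmonic off $S$, and our bounds show that it extends across $S$. The mean value inequality gives
$$\Phi(t_0)\le-\tfrac29c_0\,\alpha NH+c\,\alpha^2NB+o(H).\tag6$$

*The lower bound.* We now work on $Z_{t_0}$, and write $\|du\|^2=\int du\wedge d^cu\wedge\Omega^{k-1}$. The difficulty is that $\Omega$ may degenerate as $r\to\infty$.

By Schwarz's lemma again, $\phi_1$ dominates on balls $\mathcal B_i^0=\{|L^0(X)|<\epsilon_1\}$ about the $P_i$, with $\epsilon_1$ small and fixed. On them $\Omega$ stays in a compact family of Kähler forms, and elsewhere $\Omega\ge\eta$. So $\eta_*=O(\Omega)$. We claim that
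$$\int(-\phi)\,\eta\,\Omega^{k-1}\le cNB.\tag7$$
The part over the $\mathcal B_i^0$ satisfies this, since there $\phi=-2B_1+\log|L^0(X)|^2+O(1)$.

For the rest, diagonalize the restriction of $\sum|Q_a|^2$ to $Z_{t_0}$. Up to a fixed factor it is $\sum e^{-2\nu_b}|S_b|^2$, with $S_b$ orthonormal and $\nu_b\ge0$. By (3), (4) and interlacing of eigenvalues, $\sum\nu_b\le cNj^{k+1}B$. Put
$$\psi_s=\frac1j\log\frac{\sum e^{-2s\nu_b}|S_b|^2}{\sum|S_b|^2}\le0\qquad(0\le s\le1).$$
The Monge–Ampère energy
$$I_{\eta_j}(\psi)=\frac1{k+1}\sum_{a=0}^k\int\psi\,\eta_j^a\,(\eta_j+dd^c\psi)^{k-a}$$
is increasing on $\eta_j$-plurisubharmonic functions and convex along subgeodesics such as $\psi_s$ ([GZ]). Its derivative at $s=0$, estimated by (5), gives $I_{\eta_j}(\psi_1)\ge-cNB$.

Let $\phi'\le0$ be the smooth function obtained by truncating $\phi$ at the level $-2B_1-O(1)$, inside the $\mathcal B_i^0$ only. It is $2\eta$-plurisubharmonic. Outside these balls $\phi_2=\psi_1+O(1)$, so $\phi'\ge2\psi_1-cB\ge15\psi_1-cB$ everywhere. Since $3\eta\le15\eta_j$,
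$$\int(-\phi')(3\eta+dd^c\phi')^k\le-(k+1)\,I_{15\eta_j}(\phi')\le-(k+1)\,I_{15\eta_j}(15\psi_1-cB)\le cNB.$$
As $\eta\le\Omega$, this proves (7).

For $k\ge2$ write $\eta\,\Omega^{k-1}-3^{k-1}\eta^k=dd^c\phi\wedge\mathcal R$, where
$$\mathcal R=\eta\sum_{a=0}^{k-2}\Omega^a(3\eta)^{k-2-a},\qquad0\le\mathcal R\le c\,\eta\,\Omega^{k-2}.$$
We may integrate by parts, because the factor $\eta$ makes the boundary terms on spheres of radius $\varepsilon$ about the $P_i$ of size $O(\varepsilon^2|\log\varepsilon|)$. By (7), $\int d\phi\wedge d^c\phi\wedge\mathcal R\le cNB$. The Cauchy–Schwarz inequality then gives
$$\Big|\int u\,(\eta\,\Omega^{k-1}-3^{k-1}\eta^k)\Big|\le c\sqrt{NB}\,\|du\|.\tag8$$
For $k=1$ the left side is zero.

Define $v^0$ and $\tau^0$ like $v$ and $\tau$, but using $\zeta^0=2L^0(X)/\epsilon_1$ on $\mathcal B_i^0$. On each ball, $\log|\zeta|-\log|\zeta^0|$ is a constant between $0$ and $cB$. The integral of $d^c\log|\zeta^0|^2\wedge\Omega^{k-1}$ over each level set of $|\zeta^0|$ is at most $2$, if $\epsilon_1$ is small. Hence $\|d(v-v^0)\|^2\le cNB$, and
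$$\Big|\int u\,(\tau-\tau^0)\,\Omega^{k-1}\Big|\le c\sqrt{NB}\,\|du\|.\tag9$$

Let $\mu_1=\alpha\tau^0\Omega^{k-1}-3^{k-1}(\beta/n)\eta^k$. It has total mass $d$ and density $O(1)$. By (8) and (9),
$$\mathcal I(u)\le2\int u\,\mu_1+c\,\alpha^2NB-\tfrac12\|du\|^2.$$
Let $\hat\mu_0$ be the multiple of $\mu_0$ of mass $d$. By Jensen's inequality,
$$2d\log\int e^u\mu_0-\mathcal I(u)\ge2\int u\,(\hat\mu_0-\mu_1)+\tfrac12\|du\|^2-c\,\alpha^2NB-O(1).$$
By the Poincaré inequality for $\eta_*$, the first two terms on the right have sum at least $-O(1)$. Lemma 5 therefore gives
$$\Phi(t_0)\ge-c\,\alpha^2NB-O(1).\tag{10}$$

Compare (6) and (10), divide by $\alpha NH$ and let $r\to\infty$. We obtain $c_0\le c\,\alpha n\le c\beta$. Since $c_0$, $c_1$ and $k$ were fixed before $\beta$, this is a contradiction, and the theorem is proved. ∎

**Remarks:** 1. Let $X\to B$ be a family of complex projective curves whose general member is smooth and connected of genus $g\ge2$. Let $X_B^n$ be a projective model of the main component of its $n$-th fibred power. For $n>N(g)$, the theorem shows that $X_B^n$ has no Zariski dense entire curve. If the family has maximal variation, a dense open subset of $X_B^n$ is quasi-finite over $M_{g,n}$, and every non-constant entire curve lies in its complement. These varieties are of general type for large $n$ by [CHM], so this is the Green–Griffiths–Lang conjecture for them.

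2. No condition is imposed on the growth of the coefficients, the bad fibres or the Mordell–Weil group, and isotrivial twists are allowed. For instance, let $f\in K[x]$ be separable of degree $5$ or $6$. Then $y^2=f(x)$ has at most $N(2)$ meromorphic solutions unless this curve is constant. The fields $\mathbf C(t)$ and $\mathbf C(t,e^t)$ and all fields of elliptic functions lie in $K$, so the bound $N(g)$ also holds for non-isotrivial curves over them. The proof gives no value for $N(g)$.

3. The plane cannot be replaced by a disc, since a smooth family over a small disc has uncountably many sections. The plane enters through the lemma on the logarithmic derivative, which makes $c_1$ independent of $\epsilon$ in Lemma 3. Bogomolov's theorem, on which Lemma 5 is modelled, is false in characteristic $p$, so the argument does not conflict with the examples of [V] and [CUV].
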